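\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sm}{\mathbb{S}^{m-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator*{\essinf}{ess\,inf}

\begin{document}

\title[Half-harmonic map heat flows for measurable data]{Half-harmonic map heat flows for arbitrary measurable initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We remove the smallness assumption from the Koch--Tataru existence theory for half-harmonic map heat flows. In every dimension, every measurable map into a closed connected manifold is the initial value of infinitely many global solutions that are smooth for positive times and obey a universal Carleson measure estimate. In dimension $n\ge2$, every homogeneous datum gives rise to infinitely many smooth self-similar expanders, whatever its size or topology. For spheres we find a class of large data for which the flow is well-posed, and we show that the hemisphere is the exact threshold for uniqueness. All results hold for diffusion of any order $0<\alpha\le2$, and in particular for the conventional harmonic map heat flow.
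\end{abstract}

\maketitle

\section{Introduction}

Half-harmonic maps, introduced in \cite{DaLioRiviere}, are the critical points of the $\dot H^{1/2}$ seminorm among maps into a closed submanifold $N\subset\R^m$. Their harmonic extensions are harmonic maps with free boundary on $N$, and they are minimal discs when the domain is a line or a circle. We study the Cauchy problem for the associated $L^2$ gradient flow. Our arguments do not depend on the order of the diffusion, so we consider
\begin{equation}\label{eq:flow}
\partial_tu+(-\Delta)^{\frac\alpha2}u\perp T_uN,\qquad u:\R^n\times(0,\infty)\to N,
\end{equation}
for $0<\alpha\le2$. The half-harmonic flow is the case $\alpha=1$, and the harmonic map heat flow is the case $\alpha=2$. For $\alpha=1$, the finite energy theory on the circle was developed in \cite{Wettstein,Struwe,Wright}. In higher dimensions, global weak solutions are known for spheres and other homogeneous targets \cite{SSW,KMS}, and global smooth solutions for small data in critical Sobolev spaces \cite{MS}. For $\alpha=2$, global weak solutions, possibly singular, exist for all closed targets \cite{ChenStruwe}, and weak solutions need not be unique \cite{Coron}.

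Rough data for the half-harmonic flow into spheres were treated by K.~Koch and Melcher \cite{KM}. They transferred the Carleson measure method of H.~Koch and Tataru \cite{KT} to this flow, as had been done for $\alpha=2$ in \cite{KL,Wang}. Data that are small in a scaling-invariant seminorm have a solution in a Carleson space $X$, small solutions are unique, and small homogeneous data generate self-similar expanders. All of this rests on a contraction argument, which leaves three questions open. Does a large datum have a solution in $X$? What can replace smallness in the uniqueness theorem? Does a large homogeneous datum have a smooth expander? On the last question, the known results for $\alpha=2$ concern equivariant maps \cite{GR,GGM}, maps into a hemisphere \cite{Li}, and weak expanders for Lipschitz data that are homotopic to a constant \cite{DL}.

We answer these questions. Existence in $X$ requires no condition at all: every measurable $a:\R^n\to N$ has a global smooth solution, with a bound that does not depend on $a$. The same is true of expanders when $n\ge2$. Uniqueness in $X$ fails for every datum, even for constants. For spheres it is restored by a stability condition, which holds for small solutions and also for many large ones. In particular, a datum with values in a compact subset of an open hemisphere of $\Sm$, $m\ge3$, has exactly one solution in the closed hemisphere, and infinitely many in each larger cap.

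The construction runs backwards in time. The flow removes a fast tangential corrugation of amplitude $\eps$ in a short time, up to an error of order $\eps^3$. If we add faster and faster corrugations to a constant map, its values perform a random walk on $N$ whose directions we are free to choose. We take amplitudes $\eps_k=\eps/\sqrt k$. Then $\sum\eps_k^2=\infty$, so the walk can travel far, while the errors are summable. At the point $x$ we let the walk move along a shortest geodesic through $a(x)$. Since $N$ has finite diameter, it converges to $a(x)$ with bounded expected quadratic variation, and this bound is the Carleson estimate. A maximum principle then provides an exact solution close to the corrugated map.

Several ingredients have a history. Iterated corrugations go back to Nash \cite{Nash}, and the use of stopped random walks to build rough functions with small increments to Kahane \cite{Kahane}. The link between harmonic maps and manifold-valued martingales with prescribed limit is developed, under convexity or smallness assumptions, in \cite{Kendall,Picard}. Our uniqueness proof is a nonlocal form of the maximum principle of J\"ager and Kaul \cite{JK}. The closest counterparts of our existence theorem concern the Navier--Stokes equations. There, cascades of frequencies give non-uniqueness for certain large critical data \cite{CP} and for all smooth data \cite{CDP}, as well as global solutions, smooth for positive times, from very rough periodic data \cite{CH}. Those cascades are driven by the Reynolds stress and attain the datum in weak topologies. Ours is driven by the compactness of the target and attains the datum almost everywhere.

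\section{Main Results}

\subsection{Function spaces}

Throughout, $n\ge1$, $0<\alpha\le2$, and $N\subset\R^m$ is a smooth closed connected submanifold of positive dimension. Constants $c,C>0$ depend only on $n,\alpha,N$ unless stated otherwise. We write
\[
\Lambda=(-\Delta)^{\frac\alpha2},\qquad L=\partial_t+\Lambda,\qquad S(t)=e^{-t\Lambda},\qquad G_\tau f(t)=\int_\tau^tS(t-s)f(s)\,ds,
\]
and $G=G_0$. The energy density is $\Gamma(f)=\Gamma(f,f)$, where $\Gamma(f,g)=\nabla f\cdot\nabla g$ if $\alpha=2$ and
\[
\Gamma(f,g)(x)=\frac{c_{n,\alpha}}2\int_{\R^n}\frac{(f(x)-f(y))\cdot(g(x)-g(y))}{|x-y|^{n+\alpha}}\,dy
\]
otherwise, with $c_{n,\alpha}$ the constant in the singular integral for $\Lambda$. Equation \eqref{eq:flow} reads $Lu=F(u)$, where $F(u)$ is the normal part of $\Lambda u$. For $N=\Sm$ we have $F(u)=\Gamma(u)u$. Set
\begin{gather*}
\|f\|_Y=\sup_{t>0}t\|f(t)\|_\infty+\sup_{x\in\R^n,\,r>0}\int_0^{r^\alpha}\fint_{B_r(x)}|f|\,dy\,dt,\\
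[u]_X^2=\|\Gamma(u)\|_Y+\|t^{2/\alpha}\Gamma(\nabla u)\|_Y .
\end{gather*}
For $\alpha=1$, $\Gamma(u)$ is the quantity $|d_{1/2}u|^2_{od}$ of \cite{KM}, and $[u]_X$ is equivalent to the seminorm of their space $X_\infty$. For bounded $b:\R^n\to\R^m$ we use Garsia's form of the $\mathrm{BMO}$ seminorm (cf. \cite[Chapter VI]{Garnett}),
\[
[b]_*^2=\sup_{x,t}\big(S(t)|b|^2-|S(t)b|^2\big)(x).
\]

A function on $\R^n\times I$ is \emph{regular} if it is smooth and, together with all its derivatives, bounded on $\R^n\times J$ for each compact $J\subset I$. A \emph{solution with datum $a$} is a regular map $u:\R^n\times(0,\infty)\to N$ that solves \eqref{eq:flow} and satisfies $u(t)\to a$ in $L^1_{\rm loc}$ as $t\to0$. If $[u]_X<\infty$, then by Lemma \ref{lem:mild} it is a mild solution in the sense of \cite{KM}, and $u(t)\to a$ almost everywhere.

\subsection{Existence and non-uniqueness}

\begin{theorem}[Existence]\label{thm:exist}
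There is $C=C(n,\alpha,N)$ with the following property. For every measurable $a:\R^n\to N$, every $o\in N$ and every $\eta>0$, there is a solution $u$ with datum $a$ such that
\begin{itemize}
\item[(i)] $[u]_X\le C$;
\item[(ii)] $t^{1/\alpha}\|\nabla u(t)\|_\infty$ is at most $\eta$ for all $t>0$ and tends to $0$ as $t\to0$;
\item[(iii)] $|u-o|\le\eta$ on $\R^n\times[\eta,\infty)$.
\end{itemize}
In particular, every datum has infinitely many solutions satisfying {\rm(i)} and {\rm(ii)}.
\end{theorem}

By (ii), the pointwise part of $\|\Gamma(u)\|_Y$ can be arbitrarily small. It is therefore the smallness of the Carleson part that is essential for the uniqueness theorems in \cite{KM,Wang}. If $a$ is $\mathbb Z^n$-periodic, the proof gives periodic solutions, so the theorem also holds on the torus.

We do not claim an energy inequality at $t=0$, and for a constant datum it must fail. Thus Theorem \ref{thm:exist} is consistent with weak--strong uniqueness \cite{KMS}. It says nothing about the lifespan of the classical solution issuing from a smooth datum.

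\subsection{Well-posedness}

Let $N=\Sm$. We call a solution \emph{$M$-stable} if there is a regular function $h$ with
\begin{equation}\label{eq:stable}
1\le h\le M,\qquad Lh\ge\Gamma(u)h,
\end{equation}
and \emph{stable} if this holds for some $M$. If $\theta=\sup G\Gamma(u)<1$, then $h=1+G\Gamma(u)/(1-\theta)$ satisfies \eqref{eq:stable}. By \eqref{eq:YG} below, solutions that are small in $X$ are therefore stable.

\begin{theorem}[Uniqueness and continuous dependence]\label{thm:unique}
If $u,u'$ are $M$-stable solutions with data $a,a'$, then $\|u-u'\|_\infty\le M\|a-a'\|_\infty$. In particular, each datum has at most one stable solution.
\end{theorem}

\begin{theorem}[Existence of stable solutions]\label{thm:stable}
Let $a:\R^n\to\Sm$ be measurable. Suppose that some $b\in L^\infty(\R^n;\R^m)$ satisfies $a\cdot b\ge1$ a.e. and $[b]_*\le\frac12$. Then there is an $M$-stable solution with datum $a$, where $M=10\|b\|_\infty$, and $[u]_X\le C(M)$.
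\end{theorem}

The choice $b=a$ gives a small data theorem with an explicit constant. A constant $b$ gives all measurable data with values in a compact subset of an open hemisphere. For the latter, the range in which uniqueness holds can be determined exactly. Fix a unit vector $\nn\in\R^m$.

\begin{theorem}[Threshold for uniqueness]\label{thm:sharp}
Let $m\ge3$ and let $a:\R^n\to\Sm$ be measurable with $\essinf a\cdot\nn>0$. Exactly one solution with datum $a$ satisfies $u\cdot\nn\ge0$. For every $\delta>0$, infinitely many solutions with datum $a$ satisfy $u\cdot\nn\ge-\delta$ and $[u]_X<\infty$.
\end{theorem}

\subsection{Relation with $\mathrm{BMO}$}

For $\alpha=1$, the data in \cite{KM} are measured by a seminorm $[a]_{\mathcal A_\infty}$, whose square is the Carleson part of $\|\Gamma(S(\cdot)a)\|_Y$. It is estimated there by the seminorm of $Q_0\subsetneq\mathrm{BMO}$. By \cite[Section 4.1]{KM}, the Carleson part controls the pointwise part. Hence \eqref{eq:garsia} and \eqref{eq:YG} below show that $[a]_{\mathcal A_\infty}\simeq[a]_*$. The global smallness condition of \cite{KM} is thus precisely smallness in $\mathrm{BMO}$, and Theorem \ref{thm:stable} covers it.

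\subsection{Homogeneous initial data and self-similar expanders}

If $a$ is homogeneous of degree zero, a stable solution is self-similar by Theorem \ref{thm:unique}. For $n=1$, Theorem \ref{thm:stable} therefore provides an expander for every jump between two points of the sphere that are not antipodal. In higher dimensions no restriction on the datum or on the target is needed.

\begin{theorem}[Self-similar expanders]\label{thm:expander}
Let $n\ge2$, let $\varphi:\mathbb S^{n-1}\to N$ be measurable, and let $o\in N$ and $\eta>0$. There is a solution with datum $a(x)=\varphi(x/|x|)$ of the form $u(x,t)=U(x/t^{1/\alpha})$ such that
\[
[u]_X\le C(n,\alpha,N),\qquad\|\nabla U\|_\infty\le\eta,\qquad|U-o|\le\eta\ \text{ on }B_{1/\eta}(0).
\]
In particular, $a$ has infinitely many smooth expanders.
\end{theorem}

This includes $x/|x|$ as a map into $\mathbb S^{n-1}$. The degree is no obstruction, because $U(r\omega)\to\varphi(\omega)$ as $r\to\infty$ for almost every $\omega$, but not uniformly.

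\section{Preliminaries}

\subsection{The fractional heat equation}

The kernel of $S(t)$ is $p_t(x)=t^{-n/\alpha}p_1(x/t^{1/\alpha})$, where $p_1$ is a positive, radially decreasing probability density whose derivatives are bounded and integrable. Regular functions satisfy
\begin{align}
L(f\cdot g)&=f\cdot Lg+g\cdot Lf-2\Gamma(f,g),\label{eq:product}\\
L\Phi(f)&\le d\Phi(f)Lf\quad\text{for smooth convex }\Phi,\label{eq:convex}\\
f(t)&=S(t-\tau)f(\tau)+G_\tau Lf(t).\label{eq:duhamel}
\end{align}
If $f$ is bounded and $f(\tau)\to f_0$ in $L^1_{\rm loc}$ as $\tau\to0$, then $S(t-\tau)f(\tau)\to S(t)f_0$ pointwise. Applying this to $f=|S(t)b|^2$ with $b$ bounded gives
\begin{equation}\label{eq:garsia}
S(t)|b|^2-|S(t)b|^2=2G\Gamma(S(\cdot)b)(t).
\end{equation}
For $b\in C_b^\infty$, Jensen's inequality gives $\Gamma(S(s)b)\le S(s)\Gamma(b)$, and so
\begin{equation}\label{eq:poincare}
S(t)|b|^2-|S(t)b|^2\le2t\,S(t)\Gamma(b).
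\end{equation}

Let $f\ge0$ and $0<\theta<1$. Since $p_r\le\theta^{-n/\alpha}p_t$ for $\theta t\le r\le t$, splitting the time integral at $(1-\theta)t$ yields
\begin{equation}\label{eq:split}
Gf(t)\le|\log(1-\theta)|\,\sup_{s>0}s\|f(s)\|_\infty+\theta^{-n/\alpha}S(t)\int_0^tf(s)\,ds.
\end{equation}
On the other hand, $\int_0^{r^\alpha}\fint_{B_r(x)}f\le CGf(x,2r^\alpha)$. Consequently
\begin{equation}\label{eq:YG}
\|f\|_Y\simeq\sup_{t>0}t\|f(t)\|_\infty+\sup Gf.
\end{equation}

\subsection{Classical solutions}

Let $P(q)$ be the orthogonal projection onto $T_qN$. Let $\Pi\in C_c^\infty(\R^m;\R^m)$ agree near $N$ with the nearest point projection. For $q\in N$ and $\xi\in T_qN$, we have $d\Pi(q)=P(q)$, and $d^2\Pi(q)[\xi,\xi]$ is the second fundamental form, which is normal to $N$.

We extend the nonlinearity to $\R^m$-valued maps by $F(u)=\Lambda(\Pi(u))-d\Pi(u)\Lambda u$. For $\alpha=2$ this is $-d^2\Pi(u)[\nabla u,\nabla u]$. For $\alpha<2$, Taylor's formula gives
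\[
F(u)(x)=\int_{\R^n}\frac{B(u(x),u(x+z))[u(x+z)-u(x),u(x+z)-u(x)]}{|z|^{n+\alpha}}\,dz,
\]
where the bilinear form $B$ has $C_b^\infty$ coefficients. In both cases
\begin{equation}\label{eq:F}
|F(u)|\le C\Gamma(u),\qquad|\nabla F(u)|\le C\|\nabla u\|_\infty\Gamma(u)+C\Gamma(u)^{\frac12}\Gamma(\nabla u)^{\frac12}.
\end{equation}
Put $\beta=\min\{1,3\alpha/4\}$ and let $[\,\cdot\,]_\beta$ be the H\"older seminorm. Splitting the integral for $\Gamma$ at a suitable radius shows that
\begin{equation}\label{eq:interp}
\|\Gamma(f)\|_\infty\le C\|f\|_\infty^{2-\alpha/\beta}[f]_\beta^{\alpha/\beta}\le C\|f\|_\infty^{2-\alpha}\|\nabla f\|_\infty^\alpha.
\end{equation}
By the Leibniz rule, $F:C^{k,\beta}\to W^{k,\infty}$ is therefore Lipschitz on bounded sets, and for $k\ge1$
\begin{equation}\label{eq:tame}
\|\nabla^kF(u)\|_\infty\le C\big(k,\|u\|_{C^{k-1,\beta}}\big)\big(1+\|\nabla^ku\|_{C^{0,\beta}}\big).
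\end{equation}

\begin{lemma}\label{lem:classical}
{\rm(a)} Every $b\in C_b^\infty(\R^n;N)$ is the initial value of a regular $N$-valued solution on a maximal interval $[0,T)$. If $T<\infty$, then $\|\nabla u(t)\|_\infty$ is unbounded as $t\to T$.

{\rm(b)} There is $\eta_0>0$ with the following property. Let $u$ be a regular solution on $[t-\sigma,t]$ such that $|u(x,s)-u(y,s)|\le\eta\le\eta_0$ whenever $|x-y|^\alpha\le\sigma$ and $t-\sigma\le s\le t$. Then
\[
\sigma^{j/\alpha}\|\nabla^ju(t)\|_\infty\le C_j\quad(j\ge1),\qquad\sigma^{1/\alpha}\|\nabla u(t)\|_\infty\le C\sqrt\eta.
\]
\end{lemma}

\begin{proof}
(a) For $t\le1$ we have $\|S(t)f\|_{C^{0,\beta}}\le Ct^{-\beta/\alpha}\|f\|_\infty$, and $\beta/\alpha<1$. So the contraction principle solves $u=S(\cdot)b+GF(u)$ locally in each $C^{k,\beta}$. By \eqref{eq:tame} and the singular Gronwall lemma, all these norms stay finite as long as the $C^{0,\beta}$ norm does. Time derivatives are bounded by the equation.

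It remains to check the constraint. The map $r=u-\Pi(u)$ satisfies $Lr=-d\Pi(u)F(u)$. While $u$ is close to $N$, this is tangent to $N$ at $\Pi(u)$ and hence orthogonal to $r$. Thus $L|r|^2\le0$, and $r=0$ by \eqref{eq:duhamel} and continuity.

(b) By scaling we may assume that the time interval is $[0,1]$. Mollifying at unit scale writes $u(s)$ as a bounded function with gradient at most $C\eta$ plus a function bounded by $\eta$. Hence $[S(r)u(s)]_\beta\le C\eta^\beta r^{-\beta/\alpha}$ for $r\le1$. Let $H(T)=\sup_{s\le T}s^{\beta/\alpha}[u(s)]_\beta$. Duhamel's formula on $[s/2,s]$ and \eqref{eq:interp} give
\[
H(T)\le C\eta^\beta+CH(T)^{\alpha/\beta}.
\]
Since $H$ is continuous, $H(0)=0$ and $\alpha/\beta>1$, we get $H(1)\le2C\eta^\beta$ if $\eta_0$ is small.

Suppose now that $\|u\|_{C^{k-1,\beta}}$ is bounded on $[t_k,1]$, where $t_k=1-2^{-k}$. Let $D=\sup_{t_k\le s\le1}(s-t_k)^{k/\alpha}\|\nabla^ku(s)\|_\infty$, which is finite. Duhamel's formula from time $(s+t_k)/2$, \eqref{eq:tame} and the singular Gronwall lemma give
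\[
\|\nabla^ku(s)\|_{C^{0,\beta}}\le C_k(1+D)(s-t_k)^{-(k+\beta)/\alpha}.
\]
Interpolating with $\|u\|_\infty\le C$ yields $D\le C_k(1+D)^{k/(k+\beta)}$. So $D\le C_k$, and the induction continues. The last estimate follows by interpolating between the oscillation bound and the bound for $\nabla^2u$.
\end{proof}

By the Arzel\`a--Ascoli theorem, a sequence of regular solutions with
\begin{equation}\label{eq:typeI}
t^{j/\alpha}\|\nabla^ju(t)\|_\infty\le C_j\qquad(j\ge1)
\end{equation}
has a subsequence that converges locally smoothly to a regular solution. Along it, $\Lambda u$ and $\Gamma(u)$ converge pointwise.

\begin{lemma}\label{lem:mild}
{\rm(a)} If a regular solution on $(0,\infty)$ satisfies \eqref{eq:typeI} and $G\Gamma(u)\le C_0$, then $[u]_X\le C(C_0,C_1,C_2)$.

{\rm(b)} If $u$ is a solution with datum $a$ and $[u]_X<\infty$, then $u=S(\cdot)a+GF(u)$, and $u(t)\to a$ a.e. as $t\to0$.
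\end{lemma}

\begin{proof}
(a) The pointwise bounds follow from \eqref{eq:interp}. By \eqref{eq:product} and \eqref{eq:F},
\[
L\big(t^{2/\alpha}|\nabla u|^2\big)+\tfrac32t^{2/\alpha}\Gamma(\nabla u)\le\tfrac2\alpha t^{2/\alpha-1}|\nabla u|^2+C\Gamma(u).
\]
Comparing $\nabla u$ with its mollification at scale $r$, as in \cite[Section 3.3]{KM}, gives $|\nabla u|^2\le Cr^{\alpha-2}\Gamma(u)+Cr^\alpha\Gamma(\nabla u)$. For $\alpha=2$ this is trivial. Taking $r^\alpha$ to be a small multiple of $t$, we obtain
\[
L\big(t^{2/\alpha}|\nabla u|^2\big)+t^{2/\alpha}\Gamma(\nabla u)\le C\Gamma(u).
\]
By \eqref{eq:duhamel}, $G(t^{2/\alpha}\Gamma(\nabla u))$ is bounded, and \eqref{eq:YG} applies.

(b) The formula follows from \eqref{eq:duhamel} as $\tau\to0$. The functions $g_\tau=\int_0^\tau\Gamma(u)\,ds$ are uniformly locally integrable and decrease to $0$ a.e. At a Lebesgue point of $g_\tau$, \eqref{eq:split} gives
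\[
\limsup_{t\to0}G\Gamma(u)(t)\le|\log(1-\theta)|\,[u]_X^2+\theta^{-n/\alpha}g_\tau.
\]
Let $\tau\to0$ along a sequence and then let $\theta\to0$. This shows that $GF(u)\to0$ a.e., while $S(t)a\to a$ a.e.
\end{proof}

\section{Approximate solutions}

\subsection{A perturbation estimate}

The residual of a regular $N$-valued map $v$ is $R(v)=P(v)Lv=Lv-F(v)$. The next result corrects a small residual. It does not require $v$ to be small in $X$.

\begin{proposition}\label{prop:perturb}
There is $\kappa>0$ with the following property. Let $v:\R^n\times(0,\infty)\to N$ be regular, and let $W,f\ge0$ be measurable with $tW$ and $tf$ bounded. Suppose that $Gf\le\kappa$ and that, almost everywhere,
\begin{equation}\label{eq:hyp}
\Gamma(v)\le W,\qquad|R(v)|^2\le Wf,\qquad W\,Gf\le\kappa f,\qquad t^{2/\alpha}|\nabla v|^2\le\kappa.
\end{equation}
Then exactly one regular solution $u$ on $(0,\infty)$ satisfies $|u-v|^2\le2Gf$. This solution obeys \eqref{eq:typeI} and $G\Gamma(u-v)\le2Gf$.
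\end{proposition}

\begin{proof}
For $p,q\in N$, the part of $p-q$ normal to $N$ at $p$ is at most $C|p-q|^2$. So for a regular solution $u$ and $w=u-v$, \eqref{eq:F} gives
\[
2w\cdot(F(u)-F(v))\le C|w|^2\big(\Gamma(u)+\Gamma(v)\big)\le C_*|w|^2\big(\Gamma(v)+\Gamma(w)\big)
\]
with a constant $C_*\ge1$. As long as $C_*|w|^2\le1$, \eqref{eq:product} therefore implies
\begin{equation}\label{eq:basic}
L|w|^2+\Gamma(w)\le C_*\Gamma(v)|w|^2+2|w||R(v)|.
\end{equation}
The right-hand side is at most $2C_*W|w|^2+f$. We fix $\kappa$ with $8C_*\kappa\le1$ and $4\sqrt\kappa\le\eta_0$.

For $\tau>0$, let $u$ be the maximal solution with $u(\tau)=v(\tau)$. By \eqref{eq:duhamel}, \eqref{eq:basic} and \eqref{eq:hyp},
\[
|w|^2+G_\tau\Gamma(w)\le2Gf+2C_*G_\tau\big(W(|w|^2-2Gf)_+\big).
\]
Since $W$ is bounded for $t\ge\tau$, Gronwall's lemma shows that $(|w|^2-2Gf)_+=0$. Hence
\[
|w|^2+G_\tau\Gamma(w)\le2Gf\le2\kappa,
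\]
and the condition $C_*|w|^2\le1$ persists by continuity. It follows that $|u(x,s)-u(y,s)|\le4\sqrt\kappa$ for $|x-y|^\alpha\le s$. Lemma \ref{lem:classical}, with $\sigma=\min\{t-\tau,t/2\}$, shows that $u$ is global and obeys \eqref{eq:typeI} for $t\ge2\tau$. Letting $\tau\to0$ along a subsequence and using Fatou's lemma, we obtain the required solution $u$.

Let $u'$ be another solution with $|u'-v|^2\le2Gf$, and put $y=|u-u'|^2\le8Gf$. Inequality \eqref{eq:basic}, with $u$ in the role of $v$, gives $Ly\le C_*\Gamma(u)y$. Moreover $S(t-\tau)y(\tau)\le8\int_0^\tau S(t-s)f(s)\,ds\to0$ as $\tau\to0$. Thus $y\le C_*G(\Gamma(u)y)$. Since
\[
G\big(\Gamma(u)Gf\big)\le2G(W\,Gf)+2\kappa\,G\Gamma(u-v)\le6\kappa\,Gf,
\]
iteration gives $y\le8(3/4)^lGf$ for all $l$, and so $y=0$.
\end{proof}

\subsection{Steering the values}\label{sec:steer}

To prove Theorem \ref{thm:sharp} along with Theorems \ref{thm:exist} and \ref{thm:expander}, we consider two settings. In each of them, $K\subset N$ contains $o$ and the values of the datum, and a function $\ell\ge0$ is to be kept small.
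\begin{itemize}
\item[(I)] $N$ is arbitrary, $K=N$ and $\ell=0$.
\item[(II)] $N=\Sm$ with $m\ge3$, $K=\{q\cdot\nn\ge0\}$ and $\ell(q)=(-q\cdot\nn-3\delta)_+$, where $0<\delta<\frac14$. Here constants may also depend on $\delta$.
\end{itemize}

\begin{lemma}\label{lem:bellman}
There are $c,\eps_*>0$ and a Lipschitz function $V:N\times K\to[0,1]$ with $V(p,p)=0$ and $V(q,p)\ge c|q-p|$, such that the following holds. If $0<\eps\le\eps_*$ and $|q-p|\ge2\eps$, then some unit vector $\xi\in T_qN$ satisfies
\[
\fint_0^{2\pi}V\big(\Pi(q+\eps\xi\sin\vartheta),p\big)\,d\vartheta\le V(q,p)-c\eps^2
\]
and $\ell(\Pi(q+r\xi))\le\ell(q)$ for $|r|\le\eps$.
\end{lemma}

\begin{proof}
The geodesic $\gamma(r)=\exp_q(r\xi)$ differs from $\Pi(q+r\xi)$ by $O(|r|^3)$. It therefore suffices to prove the first inequality with $\gamma(\eps\sin\vartheta)$.

In setting (I), let $d$ be the geodesic distance and $V=1-e^{-d}$. Let $\xi$ point along a shortest geodesic from $q$ to $p$. Then $d(\gamma(r),p)\le d(q,p)-r$ for $|r|\le\eps$. The claim follows because $d$ is bounded and $\fint e^{\eps\sin\vartheta}\,d\vartheta\ge1+\eps^2/4$.

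In setting (II), let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,\delta]$ and $\chi'=\delta^{-2}$ on $[2\delta,\infty)$. For a constant $\Theta\ge1$ to be chosen, put
\[
D(q,p)=|q-p|+\chi(-q\cdot\nn),\qquad V=1-e^{-\Theta D}.
\]
Along $\gamma$ we have $V''=\Theta e^{-\Theta D}(D''-\Theta D'^2)$. We take $\eps_*\le\delta/4$. Then the condition on $\ell$ is automatic when $q\cdot\nn\ge-2\delta$.

If $|q-p|\le\delta/2$, let $\xi$ point towards $p$. For $|r|\le\eps$ we have $D=2\sin\frac{d(q,p)-r}2$. This is concave and $|D'|\ge\frac12$, so $V''\le-c$ on $[-\eps,\eps]$.

On the set $|q-p|\ge\delta/2$ the third derivative of $V$ along $\gamma$ is bounded. So it suffices to find an admissible $\xi$ with $D''-\Theta D'^2\le-c$ at $r=0$. Put $\omega=p/|q-p|+\chi'(-q\cdot\nn)\nn$. At $r=0$ one computes
\[
D'=-\omega\cdot\xi,\qquad\text{and}\qquad D''\le\omega\cdot q\quad\text{if }\xi\perp\nn.
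\]
A unit tangent vector $\xi\perp\nn$ exists because $m\ge3$. If $q\cdot\nn\le-2\delta$, we choose it. Then $D''\le\frac1{2\delta}-\frac2\delta\le-1$, and $\Pi(q+r\xi)\cdot\nn\ge q\cdot\nn$.

There remains the compact set where $q\cdot\nn\ge-2\delta$ and $|q-p|\ge\delta/2$. At each of its points, either $D'\ne0$ for some $\xi$, or $\omega$ is parallel to $q$. In the second case $\omega\cdot q<0$. Indeed, $\chi'=0$ forces $p=-q$, while $\chi'>0$ forces $\omega\cdot\nn>0>q\cdot\nn$. Hence the open sets $\{\min_\xi(D''-\Theta D'^2)<-1/\Theta\}$, which increase with $\Theta$, cover this compact set. One of them contains it, and this fixes $\Theta$.
\end{proof}

We need approximations of the datum whose total variation satisfies a Carleson condition. The following is a dyadic version of a theorem of Varopoulos \cite{Varopoulos}; see also \cite[Chapter VIII]{Garnett}. Let $\D_j$ be the family of dyadic cubes of side $2^{-j}$ in $\R^d$.

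\begin{lemma}\label{lem:dyadic}
For every measurable $\tilde a:\R^d\to K$ there are maps $a_j:\R^d\to K$, $j\ge0$, constant on the cubes of $\D_j$, such that $a_j\to\tilde a$ a.e. and
\[
\sum_{j\ge i}\fint_Q|a_{j+1}-a_j|\le C\qquad\text{for all }i\ge0,\ Q\in\D_i.
\]
\end{lemma}

\begin{proof}
Using the exponential map, write $K=\Psi([0,1]^l)$ with $\Psi$ Lipschitz. Taking lexicographically least preimages gives $\tilde a=\Psi\circ g$ with $g$ measurable. Each component of $g$ has a binary expansion $\sum_{r\ge1}2^{-r}\one_{E_r}$. It thus suffices to approximate an indicator $\one_E$ by $\{0,1\}$-valued functions $g_j$.

Let $m_j$ be the dyadic martingale of $\one_E$, and let $g_{-1}=0$. Put $g_j=1$ where $m_j\ge\frac23$, $g_j=0$ where $m_j\le\frac13$, and $g_j=g_{j-1}$ elsewhere. Then $g_j\to\one_E$ a.e. Moreover $\sum_{j\ge i}|g_{j+1}-g_j|$ is at most $2$ plus twice the number of upcrossings of $[\frac13,\frac23]$ by $(m_j)_{j\ge i}$. By Doob's upcrossing inequality, that number has average at most $3$ on $Q$.
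\end{proof}

Fix $\tilde a$ and a small $\eps\le\eps_*$, and put $\eps_k=\eps/\sqrt k$. No constant $C$ below depends on $\eps$, $k$ or $\tilde a$. Starting from $q_0=o$, $\lambda_0=1$ and $j_0=0$, we define maps $q_k\in C_b^\infty(\R^d;N)$ inductively.

Choose $j_k>j_{k-1}$ so large that $2^{j_k}\ge\lambda_{k-1}$ and that $q_{k-1}$ oscillates by at most $\eps_k^3$ on each $Q\in\D_{j_k}$. Let $q_Q$ be the value of $q_{k-1}$ at the centre of $Q$. Call $Q$ \emph{active} if $|q_Q-a_{j_k}|\ge2\eps_k$ on $Q$, and let $A_k$ be the union of the active cubes. For active $Q$, let $\xi_Q$ be the vector given by Lemma \ref{lem:bellman} for $q_Q$, $a_{j_k}|_Q$ and $\eps_k$. Let $0\le\psi_Q\le1$ be translates of one smooth function, compactly supported in the interior of $Q$ and equal to $1$ outside a subset of $Q$ of measure $\eps_k^3|Q|$. Set
\begin{equation}\label{eq:step}
\Xi_k=\eps_k\sum_{Q\text{ active}}\psi_Q\,P(q_{k-1})\xi_Q,\qquad q_k(z)=\Pi\big(q_{k-1}(z)+\Xi_k(z)\sin\lambda_kz_1\big).
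\end{equation}
The frequency $\lambda_k$ may be any positive integer multiple of $2\pi2^{j_k}$, so that $\lambda_k\ge2\lambda_{k-1}$. It is chosen after $\Xi_k$, and we use this freedom in the next subsection.

\begin{lemma}\label{lem:walk}
We have $q_k\to\tilde a$ in $L^1_{\rm loc}$, $\ell(q_k)\le C\eps^3$, and
\begin{equation}\label{eq:packing}
\sum_{k\ge1:\ \lambda_kr\ge1}\eps_k^2\,|A_k\cap B_r(z)|\le Cr^d\qquad\text{for all }z\in\R^d,\ r>0.
\end{equation}
\end{lemma}

\begin{proof}
On inactive cubes $q_k=q_{k-1}$. On an active cube,
\[
q_k=\Pi(q_Q+\eps_k\psi_Q\xi_Q\sin\lambda_kz_1)+O(\eps_k^3).
\]
So $\ell(q_k)\le\ell(q_{k-1})+C\eps_k^3$, and the bound on $\ell$ follows from $\sum\eps_k^3\le3\eps^3$. Each $Q\in\D_{j_k}$ contains a whole number of periods. Lemma \ref{lem:bellman} therefore gives
\[
\fint_QV(q_k,a_{j_k})\le\fint_QV(q_{k-1},a_{j_k})-c\eps_k^2\frac{|A_k\cap Q|}{|Q|}+C\eps_k^3,
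\]
and by summation the same holds for larger dyadic cubes.

Fix $l\ge1$ and $Q\in\D_{j_l}$. For $k\ge l$ let $I_k=\fint_QV(q_{k-1},a_{j_k})\in[0,1]$ and $\sigma_k=|A_k\cap Q|/|Q|$. Then
\[
I_{k+1}\le I_k-c\eps_k^2\sigma_k+C\eps_k^3+C\fint_Q|a_{j_{k+1}}-a_{j_k}|.
\]
By Lemma \ref{lem:dyadic}, the last two terms have sum at most $C$. Hence $I_k$ converges, and
\begin{equation}\label{eq:cube}
\sum_{k\ge l}\eps_k^2\sigma_k\le C.
\end{equation}
Since $\sum\eps_k^2=\infty$, we have $\liminf\sigma_k=0$. The definition of active cubes gives $I_k\le\sigma_k+C\eps_k$. So $I_k\to0$, which proves that $q_k\to\tilde a$ in $L^1(Q)$.

Finally, let $k$ be the first index in \eqref{eq:packing}. Its term is at most $Cr^d$. The cubes of $\D_{j_{k+1}}$ have side at most $1/\lambda_k\le r$, so those that meet $B_r(z)$ have total measure at most $Cr^d$. Applying \eqref{eq:cube} to them bounds the remaining terms.
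\end{proof}

\subsection{Relaxation of the corrugations}\label{sec:relax}

We treat general and homogeneous data together.

In the \emph{flat case}, put $d=n$, $\zeta(x)=x$, $\rho=1$ and $\nu=0$.

In the \emph{homogeneous case}, where $n\ge2$, put $d=n-1$, $\rho(x)=|x|$ and $\nu(x,t)=t^{-1/2}(t+|x|^\alpha)^{-1/2}$. Define $\zeta(x)\in\R^d$ by projecting $x$ radially onto the boundary of $[-\frac12,\frac12]^n$ and identifying the $2n$ open faces isometrically with the interiors of different cubes of $\D_0$. Then $\zeta$ is smooth on $2n$ open cones, which cover $\R^n$ up to a null set.

In both cases $\frac12\le\rho|\nabla\zeta_1|\le C$, and the datum is $a=\tilde a\circ\zeta$ for a measurable $\tilde a:\R^d\to K$. We apply Section \ref{sec:steer} to $\tilde a$. Fix a smooth function $\phi:[0,\infty)\to[0,1]$ with $\phi(0)=1$ and $\phi=0$ on $[1,\infty)$. Let $\chi_k(s)=e^{-s}\phi(\eps_k^2s)$, so that $|\chi_k'+\chi_k|\le C\eps_k^2e^{-s}$. Define $v_0=o$ and
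\begin{equation}\label{eq:vk}
v_k=\Pi\Big(v_{k-1}+\chi_k\big(\lambda_k^\alpha|\nabla\zeta_1|^\alpha t\big)\,\Xi_k(\zeta)\sin\lambda_k\zeta_1\Big).
\end{equation}
Then $v_k(\cdot,0)=q_k\circ\zeta$. In the flat case $v_k$ is regular on $[0,\infty)$. In the homogeneous case the added term vanishes near the boundaries of the cones, and near $x=0$ for $t>0$. So $v_k$ is smooth on $\R^n\times[0,\infty)$ except at $(0,0)$, and invariant under $(x,t)\mapsto(\lambda x,\lambda^\alpha t)$. In particular it is regular for $t>0$.

We use the notation
\[
s_k=\frac{\lambda_k^\alpha t}{\rho^\alpha},\qquad\tau_k=\frac{16}{\eps_k^2\lambda_k^\alpha},\qquad Z_k=\{t\le\tau_k\rho^\alpha\},\qquad\mu_k=\frac{s_k}t\,e^{-s_k/4}\,\one_{Z_k}.
\]
Since $\rho^\alpha|\nabla\zeta_1|^\alpha\ge\frac14$, the added term in \eqref{eq:vk} is supported in $\{t\le\tau_k\rho^\alpha/4\}$.

\begin{lemma}\label{lem:relax}
If $\lambda_k$ is large enough, depending on all previous choices, then a.e. on $Z_k$
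\begin{gather}
|R(v_k)|\le C\eps_k^3\mu_k,\qquad\Gamma(v_k)\le C\big(\eps_k^2\one_{A_k}(\zeta)+\eps_k^3\big)\mu_k,\label{eq:in1}\\
t^{1/\alpha}|\nabla v_k|+|v_k-q_{k-1}\circ\zeta|\le C\eps_k.\label{eq:in2}
\end{gather}
Outside $Z_k$ we have $v_k=v_{k-1}$ and
\begin{equation}\label{eq:out}
|R(v_k)-R(v_{k-1})|+|\Gamma(v_k)-\Gamma(v_{k-1})|\le C\sqrt{\tau_k}\,\nu.
\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta$ be defined at $x_0$. By homogeneity we may assume that $\rho(x_0)=1$. We freeze the slowly varying quantities:
\[
q=q_{k-1}(\zeta(x_0)),\qquad\xi=\Xi_k(\zeta(x_0))\in T_qN,\qquad\theta=\nabla\zeta_1(x_0).
\]
For $0\le s\le16\eps_k^{-2}$, we compare $\tilde v(y,s)=v_k(x_0+y/\lambda_k,s/\lambda_k^\alpha)$ with
\[
\hat v=\Pi(q+g\xi),\qquad g(y,s)=\chi_k(|\theta|^\alpha s)\sin\big(\theta\cdot y+\lambda_k\zeta_1(x_0)\big).
\]
The functions $v_{k-1}$, $\Xi_k$, $\chi_k$ and the range of $s$ do not depend on $\lambda_k$. So, as $\lambda_k\to\infty$, the difference $\tilde v-\hat v$ tends to zero with all derivatives for bounded $y$, uniformly in $x_0$ and $s$. Both maps are bounded, so the tails of the integrals for $\Lambda$ and $\Gamma$ are uniformly small. Hence, for large $\lambda_k$, the values, gradients, residuals and energy densities of $\tilde v$ and $\hat v$ at $y=0$ differ by at most $\eps_k^3e^{-s/4}$.

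It remains to estimate $\hat v$. The functions $g,\nabla g,\nabla^2g,\partial_sg$ are $O(e^{-s/4})$. Thus
\[
|\hat v-q|+|\nabla\hat v|\le C|\xi|e^{-s/4},\qquad\Gamma(\hat v)\le C|\xi|^2e^{-s/4},
\]
where $|\xi|\le\eps_k\one_{A_k}(\zeta(x_0))$. Taylor's formula gives
\[
L\hat v=(Lg)\,\xi+\tfrac12L(g^2)\,d^2\Pi(q)[\xi,\xi]+O(\eps_k^3e^{-s/4}).
\]
The sine is an eigenfunction of $\Lambda$ with eigenvalue $|\theta|^\alpha$, so $Lg=O(\eps_k^2e^{-s/4})$. The second term has size $O(\eps_k^2e^{-s/4})$ and is annihilated by $P(q)$, while $|P(\hat v)-P(q)|\le C\eps_k$. Therefore $R(\hat v)=P(\hat v)L\hat v=O(\eps_k^3e^{-s/4})$. Scaling back proves \eqref{eq:in1} and \eqref{eq:in2}.

The left-hand side of \eqref{eq:out} vanishes outside $Z_k$ in the flat case, and also if $\alpha=2$. Otherwise let $(x,t)\notin Z_k$ and $r^\alpha=t/\tau_k$. Then $|x|<r$, and $v_k(t)-v_{k-1}(t)$ is supported in $\{|y|\ge2r\}$. The left-hand side is thus at most $Cr^{-\alpha}=C\tau_k/t$. For $\tau_k\le1$ we have $t+|x|^\alpha\le2t/\tau_k$, and so $\tau_k/t\le\sqrt{2\tau_k}\,\nu$.
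\end{proof}

We now fix $\lambda_k$ so large that Lemma \ref{lem:relax} holds and
\begin{equation}\label{eq:lacunary}
\lambda_{k-1}^\alpha\tau_k\le4^{-k}\eps^8.
\end{equation}
Then the sets $Z_k$ decrease, $\tau_{k+1}/\tau_k\to0$ and $\sum\sqrt{\tau_k}\le\eps^4$. Given $J$ and a point $(x,t)$, apply \eqref{eq:in1} and \eqref{eq:in2} for the last $k\le J$ with $(x,t)\in Z_k$, if there is one, and apply \eqref{eq:out} for the later indices. This gives, for every $J$,
\begin{equation}\label{eq:vJ}
\begin{gathered}
|R(v_J)|\le C\sum_k\eps_k^3\mu_k+C\eps^4\nu,\qquad t^{1/\alpha}|\nabla v_J|\le C\eps,\\
\Gamma(v_J)\le C\sum_k\big(\eps_k^2\one_{A_k}(\zeta)+\eps_k^3\big)\mu_k+C\eps^4\nu.
\end{gathered}
\end{equation}
With a sufficiently large constant $C'$, put
\[
W=C'\Big(\sum_k\eps_k^2\mu_k+\eps^4\nu\Big),\qquad f=C'\Big(\sum_k\eps_k^4\mu_k+\eps^4\nu\Big).
\]

\begin{proposition}\label{prop:approx}
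We have $Gf\le C\eps^4$ everywhere, $Gf\le C\eps^2\eps_k^2$ on $Z_k$, and $G\Gamma(v_J)\le C$ for all $J$. If $\eps$ is small, every $v_J$ satisfies the hypotheses of Proposition \ref{prop:perturb} with these $W$ and $f$.
\end{proposition}

\begin{proof}
Since $s_{k+1}\ge2^\alpha s_k$, we have $t\sum_k\mu_k\le C$. Also $t\nu\le1$, so $tW$ and $tf$ are bounded. As $\int_0^\infty\mu_k\,dt\le4$, \eqref{eq:split} gives $G\mu_k\le C$.

In the homogeneous case $\alpha/2<n$, so the maximal function of $|x|^{-\alpha/2}$ is at most $C|x|^{-\alpha/2}$. Together with scaling, this gives $S(r)\rho^{-\alpha/2}\le C\min\{r^{-1/2},\rho^{-\alpha/2}\}$. In the flat case $S(r)\rho^{-\alpha/2}=1$. In both cases $\nu\le\sqrt{s_0}/t$ and $\mu_k\le C\sqrt{s_k}/t$, and integration in time yields
\begin{equation}\label{eq:Gmu}
G\mu_k\le C\min\{1,\sqrt{s_k}\},\qquad G\nu\le C\min\{1,\sqrt{s_0}\}.
\end{equation}
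Hence $Gf\le C\eps^4$. On $Z_k$, \eqref{eq:lacunary} gives $s_l\le4^{-k}$ for all $l<k$, so that
\[
Gf\le C\sum_{l\ge k}\eps_l^4+C\eps^42^{-k}\le C\frac{\eps^4}k=C\eps^2\eps_k^2.
\]
Since $\mu_k$ is supported in $Z_k$, it follows that $W\,Gf\le C\eps^2f$. The other inequalities in \eqref{eq:hyp} follow from \eqref{eq:vJ} and the Cauchy--Schwarz inequality.

It remains to bound $G\Gamma(v_J)$. By \eqref{eq:vJ}, \eqref{eq:Gmu} and \eqref{eq:YG}, it suffices to show that for every ball $B=B_r(x_0)$
\[
\sum_k\eps_k^2\fint_B\one_{A_k}(\zeta)\int_0^{r^\alpha}\mu_k\,dt\,dx\le C.
\]
The time integral is at most $\min\{4,(\lambda_kr/\rho)^\alpha\}$. Let $r'=r$ in the flat case and $r'=\min\{1,r/|x_0|\}$ in the homogeneous case. If $\lambda_kr'<1$ for some $k\ge1$, then $r'<\frac12$, and so $r/\rho\le2r'$ on $B$. The terms with $\lambda_kr'<1$ are therefore bounded by a geometric series.

For $g\ge0$, the average of $g\circ\zeta$ over $B$ is at most $C$ times a sum of at most $2n$ averages of $g$ over balls of radius $Cr'$. In the homogeneous case this follows from polar coordinates, using $B\subset B_{3r}(0)$ when $r'\ge\frac12$. So \eqref{eq:packing} bounds the terms with $\lambda_kr'\ge1$.
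\end{proof}

\section{Proofs of the main results}

\subsection{Existence and self-similar expanders}\label{sec:existence}

\begin{proof}[Proof of Theorems \ref{thm:exist} and \ref{thm:expander}]
We work in setting (I), using the flat case for Theorem \ref{thm:exist} and the homogeneous case for Theorem \ref{thm:expander}. Propositions \ref{prop:perturb} and \ref{prop:approx} give regular solutions $u_J$ that satisfy \eqref{eq:typeI} and
\[
|u_J-v_J|^2\le2Gf,\qquad G\Gamma(u_J)\le2G\Gamma(v_J)+4Gf\le C.
\]
In the homogeneous case $v_J$ and $Gf$ are invariant under scaling. By the uniqueness in Proposition \ref{prop:perturb}, so is $u_J$. In the same way $u_J$ is periodic if, in the flat case, the datum is $\mathbb Z^n$-periodic and all choices are made periodically.

A subsequence of $(u_J)$ converges to a regular solution $u$, which is self-similar in the homogeneous case. By Fatou's lemma and Lemma \ref{lem:mild}(a), $[u]_X\le C$. The limit $v=\lim v_J$ equals $v_k$ outside $Z_{k+1}$, and $|u-v|^2\le2Gf$. Hence \eqref{eq:in2} and Proposition \ref{prop:approx} give
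\begin{equation}\label{eq:final}
|u-q_{k-1}\circ\zeta|\le C\eps_k\ \text{ on }Z_k\setminus Z_{k+1},\qquad|u-o|\le C\eps^2\ \text{ outside }Z_1.
\end{equation}

Let $E\subset\R^n\setminus\{0\}$ be compact. Since $\tau_{k+1}/\tau_k\to0$, for small $t$ the set $E\times\{t\}$ is covered by two consecutive sets $Z_k\setminus Z_{k+1}$, and their indices tend to infinity as $t\to0$. By Lemma \ref{lem:walk}, $q_k\circ\zeta\to a$ in $L^1(E)$. As $u$ is bounded, \eqref{eq:final} shows that $u(t)\to a$ in $L^1_{\rm loc}(\R^n)$.

For $|x-y|^\alpha\le s$ we have $|u(x,s)-u(y,s)|\le C\eps$. In the flat case this improves to $C\eps_k$ for $s\le\tau_k$. Lemma \ref{lem:classical}(b) with $\sigma=t/2$ gives $t^{1/\alpha}\|\nabla u(t)\|_\infty\le C\sqrt\eps$ for all $t$. In the flat case it gives the bound $C\sqrt{\eps_k}$ for $t\le\tau_k$. Since $\tau_1\le\eps^8$, all the assertions involving $\eta$ hold once $\eps$ is small.

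Finally, take any finite set of points $o\in N$, and let $\eta$ be less than half their minimal distance. The corresponding solutions are distinct. So there are infinitely many.
\end{proof}

\subsection{Uniqueness and continuous dependence}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
Let $w=u-u'$ and $e=\frac12(\Gamma(u)+\Gamma(u'))$. Since $|u|=|u'|=1$,
\[
w\cdot Lw=\big(\Gamma(u)+\Gamma(u')\big)(1-u\cdot u')=e|w|^2.
\]
By \eqref{eq:convex}, $L\sqrt{|w|^2+\sigma^2}\le e|w|$ for $\sigma>0$. Apply \eqref{eq:duhamel}, and let $\sigma\to0$ and then $\tau\to0$. With $D_0=\|a-a'\|_\infty$, this gives $|w|\le D_0+G(e|w|)$.

Let $h,h'$ be as in \eqref{eq:stable}, and put $H=\sqrt{hh'}\in[1,M]$. The geometric mean is concave, so \eqref{eq:convex} gives $LH\ge eH$. Hence $G(eH)\le H-1$. With $D=\sup|w|/H<\infty$ we obtain
\[
\frac{|w|}H\le\frac{D_0+D(H-1)}H=D-\frac{D-D_0}H.
\]
Since $H\le M$, this forces $D\le D_0$. Therefore $|w|\le MD_0$.
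\end{proof}

\subsection{Existence of stable solutions}

\begin{lemma}\label{lem:apriori}
Let $u$ be a regular $\Sm$-valued solution on $[0,T)$, and suppose that \eqref{eq:stable} holds with $h$ regular on $[0,T)$. Then $G\Gamma(u)\le M$, the bounds \eqref{eq:typeI} hold with constants depending on $M$, and
\begin{equation}\label{eq:mean}
|u(t)-p|^2\le M\,S(t-s)|u(s)-p|^2\qquad\text{for }p\in\Sm,\ 0\le s<t<T.
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from $Lh\ge\Gamma(u)$ and \eqref{eq:duhamel}. The function $(w,h)\mapsto|w|^2/h$ is convex, and $2(u-p)\cdot Lu=\Gamma(u)|u-p|^2$. So \eqref{eq:convex} gives $L(|u-p|^2/h)\le0$, which implies \eqref{eq:mean}.

Fix $(x,t)$ and $0<\theta<1$. Since $G\Gamma(u)(x,t)\le M$, some $r\in[\theta t,t]$ satisfies
\[
r\,S(r)\Gamma(u(t-r))(x)\le M/|\log\theta|.
\]
Let $\bar u=S(r)u(t-r)(x)$, and choose $p\in\Sm$ with $p\cdot\bar u=|\bar u|$. By \eqref{eq:poincare},
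\[
S(r)|u(t-r)-p|^2(x)=2-2|\bar u|\le2(1-|\bar u|^2)\le4M/|\log\theta|.
\]
The function $S(r)|u(t-r)-p|^2$ has gradient at most $Cr^{-1/\alpha}$. Hence \eqref{eq:mean} gives
\[
|u(y,t)-p|^2\le\frac{4M^2}{|\log\theta|}+\frac{CM|x-y|}{(\theta t)^{1/\alpha}}\qquad\text{for all }y.
\]
Choosing first $\theta$ and then $\sigma_0\in(0,1)$ small in terms of $M$, we obtain $|u(x,t)-u(y,t)|\le\eta_0$ whenever $|x-y|^\alpha\le\sigma_0t$. Lemma \ref{lem:classical}(b) with $\sigma=\sigma_0t/2$ proves \eqref{eq:typeI}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Let $\tau>0$ and $r=|S(\tau)a|$. The Cauchy--Schwarz inequality for covariances gives
\[
S(\tau)a\cdot S(\tau)b\ge S(\tau)(a\cdot b)-[b]_*\sqrt{1-r^2}\ge1-\tfrac12\sqrt{1-r^2}\ge\max\big\{\tfrac12,\tfrac{\sqrt3}2r\big\}.
\]
Thus $r\ge1/(2\|b\|_\infty)$. The map $a_\tau=S(\tau)a/r$ therefore lies in $C_b^\infty(\R^n;\Sm)$, and $a_\tau\cdot S(\tau)b\ge\sqrt3/2$. Let $u_\tau$ be the maximal solution with initial value $a_\tau$, and put
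\[
z=S(t+\tau)b,\qquad g=S(t+\tau)|b|^2-|z|^2,\qquad h_\tau=10\big(u_\tau\cdot z+2g-\tfrac34\big).
\]
We have $0\le g\le\frac14$, $Lg=2\Gamma(z)$ and $2\Gamma(u_\tau,z)\le\frac14\Gamma(u_\tau)+4\Gamma(z)$. By \eqref{eq:product},
\[
Lh_\tau\ge10\,\Gamma(u_\tau)\big(u_\tau\cdot z-\tfrac14\big)\ge\Gamma(u_\tau)h_\tau.
\]
Also $h_\tau(0)\ge1$ and $h_\tau\le M$. By \eqref{eq:duhamel} and Gronwall's lemma, the negative part of $h_\tau$ vanishes. Then $Lh_\tau\ge0$, and so $h_\tau\ge1$. Lemmas \ref{lem:apriori} and \ref{lem:classical}(a) show that $u_\tau$ is global, with bounds independent of $\tau$.

Along a sequence $\tau\to0$, the pairs $(u_\tau,h_\tau)$ converge to a regular pair $(u,h)$ that satisfies \eqref{eq:flow} and \eqref{eq:stable}. By Lemma \ref{lem:mild}(a), $[u]_X\le C(M)$. Since $a_\tau\to a$ a.e., \eqref{eq:mean} with $s=0$ gives $|u(t)-p|^2\le MS(t)|a-p|^2$ for all $p\in\Sm$. Taking $p=a(x)$ at a Lebesgue point $x$ of $a$, we conclude that $u(x,t)\to a(x)$.
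\end{proof}

\subsection{Proof of Theorem \ref{thm:sharp}}

Let $\delta_0=\essinf a\cdot\nn>0$, and apply Theorem \ref{thm:stable} with $b=\nn/\delta_0$. In its proof $g=0$, so $h\ge1$ shows that the solution satisfies $u\cdot\nn>0$.

Conversely, let $u$ be any solution with datum $a$ and $u\cdot\nn\ge0$. Then $L(u\cdot\nn)=\Gamma(u)\,u\cdot\nn\ge0$, and \eqref{eq:duhamel} gives $u\cdot\nn\ge S(t)(a\cdot\nn)\ge\delta_0$. Thus $u$ is stable, with $h=u\cdot\nn/\delta_0$. By Theorem \ref{thm:unique} there is only one such solution.

For the second assertion, repeat Section \ref{sec:existence} in setting (II), with $o\in K$. By \eqref{eq:final} and Lemma \ref{lem:walk}, the resulting solutions satisfy $\ell(u)\le C\eps$. Hence $u\cdot\nn\ge-4\delta$ for small $\eps$. Varying $o$ gives infinitely many of them, and $\delta\in(0,\frac14)$ was arbitrary. \qed

\end{document}
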